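\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Rl}{\mathcal{R}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Hc}{\mathcal{H}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Construction of multi-monopole solutions for the Einstein vacuum equations in dimension $4+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
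The Kaluza--Klein monopole is a smooth static solution of the Einstein vacuum equations in dimension $4+1$. From a distance it looks like a massive, magnetically charged particle, so monopoles interact through long range forces.

We prove that every finite collection of monopoles and antimonopoles, with arbitrary distinct subluminal velocities and arbitrary impact parameters, is the final state of a smooth vacuum spacetime. This spacetime is future causally geodesically complete and has no outgoing radiation. The monopoles drift logarithmically away from straight lines, and we compute the drift for all velocities.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We consider the Einstein vacuum equations
\begin{equation}\label{eq:EVE}
\Ric(g)=0
\end{equation}
for five dimensional Lorentzian metrics that approach, at large distances, a circle bundle over Minkowski space with fibres of length $2\pi$. With these asymptotics \eqref{eq:EVE} has a soliton, found by Sorkin \cite{Sor83} and by Gross and Perry \cite{GP83}:
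\begin{equation}\label{eq:monopole}
-dt^2+V|dy|^2+V^{-1}\theta^2,\qquad V=1+\frac1{2|y|},\qquad d\theta=\sigma*dV,\qquad y\in\R^3 .
\end{equation}
Here $\theta$ is a connection form on the Hopf bundle, and $*$ is the Euclidean Hodge star. The metric is smooth across $y=0$ and has no horizon. It is called a \emph{monopole} if $\sigma=1$ and an \emph{antimonopole} if $\sigma=-1$; we use the first word for both. A Lorentz boost sets it in motion.

We ask whether a vacuum spacetime can contain several monopoles that move apart for all time. This is the hyperbolic case of the many-body problem for \eqref{eq:EVE}. The answer is yes, without any smallness or balancing condition.

\begin{theorem}[Rough form of Theorem \ref{thm:main}]\label{thm:rough}
Prescribe finitely many signs $\sigma_a=\pm1$, distinct velocities $v_a$ with $|v_a|<1$, and offsets $z_a\in\R^3$. There is a smooth, future causally geodesically complete solution of \eqref{eq:EVE} without outgoing radiation that converges, as $t\to\infty$, to monopoles with these signs and velocities. In its asymptotic rest frame the $a$-th monopole is located at $\kappa_a\log t+z_a$, with $\kappa_a$ given by \eqref{eq:kappa}.
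\end{theorem}

\paragraph{Overview of the introduction:}
Section \ref{sec:previous} describes what was known, and Section \ref{sec:heuristic} explains the expected motion. The precise theorem and the ideas behind it are in Section \ref{sec:mainthm}.

\subsection{Previous works}\label{sec:previous}

\paragraph{The many-body problem in general relativity}
The final state conjecture predicts that an isolated gravitating system splits into radiation and finitely many stationary objects that recede from each other. Even the existence of such an end state with two objects is an open problem. Kadar \cite{Kad24a} states it as a conjecture for vacuum black holes. He singles out the blueshift at the horizons and the quasilinearity of the equations as separate difficulties, and proposes to avoid the first by replacing black holes with smooth solitons, in his case supported by matter.

The existing results are of the following kinds.
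\begin{itemize}
\item Many-body \emph{initial data} can be glued \cite{CCI11}, and Chru\'sciel and Mazzeo \cite{CM03} control a part of the development of certain many-black-hole data. The late time behaviour is not known.
\item Small bodies can be inserted along geodesics of a given spacetime. This was done for solitons by Stuart \cite{Stu04} and Yang \cite{Yan14}, and for Kerr black holes by Hintz \cite{Hin23,Hin24}. These constructions cover a compact time interval of the background. Hintz extends his to all future time when the black holes merge.
\item With a positive cosmological constant, future global many-black-hole solutions exist \cite{KT93,Hin21}. There the bodies eventually lose causal contact.
\item Backward constructions from timelike infinity are known for a single black hole and exponentially decaying data \cite{DHR24}. Angelopoulos and Kadar \cite{AK26} treat scalar waves on a prescribed metric with several receding extremal black holes. That metric does not solve the field equations.
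\end{itemize}
We solve the horizonless version of the problem, using the solitons that the vacuum equations themselves provide once one dimension is compact. We know of no earlier solution of the Einstein equations with zero cosmological constant, and at least three non-compact space dimensions, that is proved to converge to several stationary bodies in relative motion. The conjecture on black holes in dimension $3+1$ is not settled here.

\paragraph{Kaluza--Klein monopoles}
Monopoles of equal sign can be placed at rest at arbitrary points \cite{GH78,GP83,Sor83}. Ruback \cite{Rub86} studied their slow motion formally, in the moduli space approximation. Explicit time dependent solutions are known in an external magnetic field \cite{DGGH94} and on a cosmological background \cite{GLP05}; neither has the asymptotics above. Bizo\'n, Chmaj and Gibbons \cite{BCG06} gave numerical and analytical evidence that a single monopole is stable within a symmetry class.

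\paragraph{Multi-solitons for wave equations}
The construction of multi-solitons by solving backwards goes back to Merle \cite{Mer90} and Martel \cite{Mar05}. Martel and Merle \cite{MM16} carried it out for the energy critical wave equation in five space dimensions. Ming, Rousset and Tzvetkov \cite{MRT15} treated water waves, a quasilinear problem with exponentially small interactions, by combining a high order approximate solution with a lossy linear estimate.

Our starting point is the work of Kadar \cite{Kad24b} on $\Box\phi=-\phi^5$ in three space dimensions, where solitons have $r^{-1}$ tails, as \eqref{eq:monopole} does. We take three ideas from it.
\begin{enumerate}
\item One improves an approximate solution to any order by alternating between two model problems. These are the flat wave equation at timelike infinity $I^+$, and a stationary equation at each soliton face $F_a$.
\item The obstructions at $F_a$ can be cancelled without moving the solitons. One adds a homogeneous solution of the problem at $I^+$ with a suitable Taylor expansion at the soliton \cite[Section 3.4]{Kad24b}.
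\item Once the error decays fast enough, an energy estimate that loses a fixed power of $t$ is sufficient.
\end{enumerate}
As in \cite{AK26}, we run the iteration with conormal bounds and do not track expansions. The use of the Bianchi identity, and of pure gauge terms that accelerate the body, is close to \cite{Hin23}. That the law of motion arises as a solvability condition goes back to Einstein, Infeld and Hoffmann \cite{EIH38}.

\subsection{Heuristic}\label{sec:heuristic}

Seen from four dimensions, a monopole is the source of a gravitational, a scalar and a magnetic field. Take two monopoles with relative Lorentz factor $\Gamma$ and put $\sigma=\sigma_a\sigma_b$. The three interactions are in the ratio $(2\Gamma^2-1):3:-4\sigma\Gamma$, and these numbers add up to $2(\Gamma-\sigma)^2$. Thus opposite monopoles at rest attract, while the force between equal monopoles is of fourth order in their relative speed. The same cancellation is familiar for D-branes \cite{Bac96}. The force decays like $t^{-2}$ along receding trajectories, so the positions should be corrected by multiples of $\log t$.

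By the equivalence principle, a monopole with acceleration $\alpha\in\R^3$ can be described as a monopole at rest in a uniform gravitational field. Replacing $-dt^2$ by $-(1+\alpha\cdot y)^2dt^2$ in \eqref{eq:monopole} changes the Ricci tensor, to first order, by $-\nabla^2(\alpha\cdot y)$. We shall see that the Hessians $\nabla^2y^i$ span exactly the obstructions at $F_a$. This suggests that the homogeneous solution in the second idea above can be chosen to be \emph{pure gauge}. In \cite{Kad24b} that solution carries radiation to null infinity. Here it carries none.

\subsection{Main theorems and ideas of the proof}\label{sec:mainthm}

Let $\eta$ be the Minkowski metric in coordinates $(x^\mu)=(t,x)$. Let $(t_a,y_a)$ be the coordinates obtained by the boost with velocity $v_a$. Write $v_{ab}$ for the velocity of the line $\{y_b=0\}$ in the coordinates $(t_a,y_a)$, and $\Gamma_{ab}=(1-|v_{ab}|^2)^{-1/2}$. Put
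\begin{equation}\label{eq:kappa}
\kappa_a=\sum_{b\ne a}\frac{(\Gamma_{ab}-\sigma_a\sigma_b)^2(\Gamma_{ab}+2\sigma_a\sigma_b)}{4(\Gamma_{ab}^2-1)}\,\frac{v_{ab}}{|v_{ab}|}.
\end{equation}

In Section \ref{sec:geometry} we build a five-manifold $M$ with a circle action, a time function $s\sim t$, and a reference metric $g_0$. The fixed points of the action are the axes $\{y_a=0\}$. In a cone around the $a$-th axis, $g_0$ is exactly \eqref{eq:monopole} in the variables $(t_a,y_a)$. Outside slightly larger cones it is $\eta+\theta^2$, where $d\theta$ decays quadratically. We use the weights
\[
\tau=(t^2+|x|^2)^{1/2},\qquad \rho=1+\min_a|y_a|.
\]
The class $\Oc^{m,p}$ (Definition \ref{def:O}) consists of tensors of size $\tau^{-p+\epsilon}\rho^{p-m}$ for every $\epsilon>0$, with matching bounds on all derivatives.

\begin{theorem}\label{thm:main}
Let $N\ge1$. For $a=1,\dots,N$ let $\sigma_a\in\{\pm1\}$, let $z_a\in\R^3$, and let $v_a\in\R^3$ be pairwise distinct with $|v_a|<1$. There are $s_1$ and a smooth, circle invariant Lorentzian metric $g$ on $M\cap\{s\ge s_1\}$ with the following properties.
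\begin{enumerate}
\item[a)] $\Ric(g)=0$ and $g-g_0\in\Oc^{1,1}$. In particular, for all $j\geq0$ and $\epsilon>0$,
\[
|\nabla^j(g-g_0)|\lesssim_{j,\epsilon}\tau^{-1+\epsilon}\rho^{-j}.
\]
\item[b)] The level sets of $s$ are complete Cauchy hypersurfaces, and $g$ is future causally geodesically complete.
\item[c)] There are functions $\mathbf x^\mu\in x^\mu+\Oc^{0,0}$ with $\Box_g\mathbf x^\mu\in\Oc^{3,1}$. They are unique up to additive constants and terms of size $O(\tau^{-1+\epsilon})$. For one such choice, with boosted versions $(\mathbf t_a,\mathbf y_a)$, the $a$-th axis is the curve
\[
\mathbf y_a=\kappa_a\log\mathbf t_a+z_a .
\]
\end{enumerate}
\end{theorem}

\begin{remark}[Radiation]
Near null and spacelike infinity $\rho\sim\tau$. By a), the first derivatives of the metric components are $O(\tau^{-2+\epsilon})$ there, and the curvature is $O(\tau^{-3+\epsilon})$. So all radiation fields vanish. Reversing time gives monopoles that come in from the infinite past with no incoming radiation.
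\end{remark}

\begin{remark}[Scope]
If $\sum_a\sigma_a=0$, the circle bundle at spatial infinity is trivial and the slices are asymptotic to $\R^3\times S^1$. We make no claim about uniqueness of $g$, or about its continuation to the past of $\{s=s_1\}$.
\end{remark}

\subsubsection{Ansatz}
We first find a metric $\bar g$ whose Ricci tensor decays faster than every power of $\tau$ (Theorem \ref{thm:ansatz}). One round of the iteration has four steps. We cancel the obstruction by an inertial force. We solve the flat wave equation with the advanced fundamental solution. We invert the Lichnerowicz Laplacian of each monopole. Finally we use the Bianchi identity to show that the gauge error created on the way is of lower order.

The order of the steps matters. The inertial force creates a new error at $I^+$, and removing that error creates a new one at $F_a$. The argument is not circular because, to leading order, only a correction that grows linearly in $|y_a|$ can change the obstruction. Also, advanced solutions are smooth across the future light cone, so null infinity needs no separate treatment.

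\subsubsection{Nonlinear solution}
We correct $\bar g$ by solving backwards in wave map gauge. The monopole has a parallel timelike vector field and hyperk\"ahler slices, so the linearised equation has a nonnegative energy. It degenerates along the three translation modes, which can grow linearly in time. To keep the growth polynomial, a general perturbation of the operator would have to be $O(t^{-2})$, whereas $\bar g-g_0$ is only of size $t^{-1}$. Diffeomorphism invariance closes this gap: it provides translation modes of $\bar g$ itself with error $o(t^{-2})$ in $L^2$. After subtracting them we obtain an estimate with polynomial loss (Proposition \ref{prop:linear}). Each further derivative costs one more power of $t$, which we can afford.

\subsection{Outline of the paper}
Section \ref{sec:notation} fixes the geometry and the function spaces, and Section \ref{sec:ansatz} constructs $\bar g$. Section \ref{sec:scattering} sets up the backward problem. Section \ref{sec:linear} proves the linear estimates, and Section \ref{sec:nonlinear} completes the proof. Two computations on the monopole are in the appendices.

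\section{Geometric set up and notation}\label{sec:notation}

All tensors are smooth and invariant under the circle action. We write $\alpha\odot\beta=\frac12(\alpha\otimes\beta+\beta\otimes\alpha)$. We fix a smooth cutoff $0\le\bar\chi\le1$ with $\bar\chi=1$ on $(-\infty,1]$ and $\bar\chi=0$ on $[2,\infty)$.

\subsection{Operators}
For a metric $g$ let $\Box_g=g^{\mu\nu}\nabla_\mu\nabla_\nu$. For one-forms $w$ and symmetric two-tensors $h$ put
\begin{gather*}
(\delta_g^*w)_{\mu\nu}=\tfrac12(\nabla_\mu w_\nu+\nabla_\nu w_\mu),\qquad \B_gh=\dv h-\tfrac12d\tr h,\\
L_gh=\Box_gh+2\mathring Rh-\Ric\circ h-h\circ\Ric,\qquad(\mathring Rh)_{\mu\nu}=R_{\mu\alpha\nu\beta}h^{\alpha\beta}.
\end{gather*}
Let $\Rl_g$ be the linearisation of the Ricci tensor at $g$. We use the standard identities
\begin{equation}\label{eq:identities}
\begin{aligned}
\Rl_g&=-\tfrac12L_g+\delta^*_g\B_g,&\qquad\B_g\Ric(g)&=0,\\
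2\B_g\delta_g^*&=\Box_g+\Ric(g),&2\Rl_g\delta^*_gw&=\mathcal L_{w^\sharp}\Ric(g).
\end{aligned}
\end{equation}
They show that the coefficients of $L_g\delta^*_g-\delta^*_g\Box_g$ are linear in $\Ric(g)$ and $\nabla\Ric(g)$. If $\Ric(g)=0$, then linearising the second identity also gives $\B_gL_g=\Box_g\B_g$.

\subsection{The monopole}
Let $P_\sigma\to\R^3\setminus\{0\}$ be the Hopf bundle with the dilation invariant connection $\theta$ of \eqref{eq:monopole}. Put $r=|y|$, $\rho=1+r$ and $U=1/(2r)$. The Taub--NUT metric $\gamma=V|dy|^2+V^{-1}\theta^2$ extends to a complete hyperk\"ahler metric on $X=P_\sigma\cup\{r=0\}\cong\R^4$ \cite{GH78}. The functions $y^i$ and $r$ are smooth on $X$. The generator $K$ of the circle action is Killing, and $K^\flat=V^{-1}\theta$.

By a tensor on $X$ we mean a time independent tensor on $\R\times X$, measured with $dt^2+\gamma$. We write $(\cdot,\cdot)$ for the $L^2(X)$ product, and $f=O_*(\rho^{-q})$ if $|\nabla^kf|\lesssim_k\rho^{-q-k}$ for all $k$. In the coframe $(dt,dy,\theta)$ on $\{r\ge1\}$ the connection coefficients are $O_*(\rho^{-2})$. The curvature is $O_*(\rho^{-3})$. For the metric \eqref{eq:monopole},
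\[
\Box=-\partial_t^2+\Delta,\qquad L=-\partial_t^2+\Delta_L,\qquad\Delta_L=\Delta+2\mathring R,
\]
where $\Delta$ is the connection Laplacian of $\gamma$. On functions,
\[
\Delta f=V^{-1}\Delta_yf,\qquad|df|^2=V^{-1}|\partial_yf|^2,\qquad\int_Xf=2\pi\int_{\R^3}fV\,dy.
\]
Hence Kato's inequality and the Hardy and Sobolev inequalities of $\R^3$ give
\begin{equation}\label{eq:hardy}
\|\rho^{-1}h\|_{L^2(X)}+\|h\|_{L^6(\{r\ge1\})}\lesssim\|\nabla h\|_{L^2(X)}
\end{equation}
for compactly supported tensors. Let $\dot H$ be their completion in the norm on the right.

The functions $y^i$ are harmonic and $\gamma$ is Ricci flat. So the tensors
\[
Z_i=\nabla^2y^i=\delta^*dy^i=O_*(\rho^{-2})
\]
are trace free and divergence free, and $\Delta_LZ_i=0$.

\begin{lemma}[Kernel elements]\label{lem:kernel}
We have $(Z_i,Z_j)=2\pi^2\delta_{ij}$. On symmetric two-tensors in $\dot H$, the form $Q(h)=\|\nabla h\|_{L^2}^2-2(\mathring Rh,h)$ is nonnegative, and its null space is spanned by $Z_1,Z_2,Z_3$. Fix compactly supported $\zeta_j$ with $(Z_i,\zeta_j)=\delta_{ij}$. Then
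\begin{equation}\label{eq:coercive}
Q(h)\gtrsim\|\nabla h\|_{L^2}^2\qquad\text{if }(h,\zeta_j)=0\text{ for }j=1,2,3.
\end{equation}
\end{lemma}
The proof is in Appendix \ref{app:kernel}.

\subsection{Geometry}\label{sec:geometry}

Write $r_a=|y_a|$, $U_a=1/(2r_a)$, $V_a=1+U_a$ and $\Gamma_a=(1-|v_a|^2)^{-1/2}$. Let $C_a(\delta)=\{r_a<\delta t_a\}$. Cutoffs that depend on $r_a/t_a$ are set to zero where $t_a\le0$.

\paragraph{Time function}
As in \cite{Kad24b}, we interpolate between the rest frames with a logarithmic cutoff. On $\{t>0\}$ put
\[
s=t+\sum_a\bar\chi\big(3+\mu\log(r_a/t_a)\big)\,(\Gamma_at_a-t).
\]
For small $\mu>0$ the cutoffs have disjoint supports inside $\{|x|<t\}$. Since $|\Gamma_at_a-t|\lesssim r_a$, the form $ds$ differs by $O(\mu)$ from a convex combination of $dt$ and one $\Gamma_adt_a$. We fix $\mu$ so small that $ds$ is uniformly timelike and $s\sim t$. We then fix $\delta\in(0,1/10)$ so small that the $a$-th cutoff equals one on $C_a(5\delta)$, and
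\begin{equation}\label{eq:delta}
t_b\ge(1+\delta)t_a\quad\text{on }C_a(5\delta)\text{ for all }b\ne a.
\end{equation}
This is possible because $t_b=\Gamma_{ab}t_a$ on the $a$-th axis. Set
\[
C_a=C_a(3\delta),\qquad\chi_a=\bar\chi\Big(\frac{r_a}{\delta t_a}\Big),\qquad\tilde\chi_a=\bar\chi\Big(\frac{r_a}{\delta t_a}-2\Big),\qquad\chi_\infty=\prod_a\big(1-\bar\chi(r_a)\big).
\]

\paragraph{Manifold and reference metric}
Over the complement of the axes take the tensor product of the circle bundles $y_a^*P_{\sigma_a}$, with the product connection $\vartheta$. On small conic sets $\vartheta=d\psi+\sum_bA_b$, where $A_b$ is a Dirac potential in the variable $y_b$ whose string avoids the set. The components of $A_b$ are homogeneous of degree $-1$, and $A_b$ is divergence free.

Over $C_a(5\delta)$ we trivialise the factors $b\ne a$ in this way, decreasing $\delta$ if necessary. This identifies the bundle with $y_a^*P_{\sigma_a}$, and $\vartheta$ with its connection form plus $A^{(a)}=\sum_{b\ne a}A_b$. We use the identification to attach the axis as in $\R\times X$. Let $M$ be the part of the resulting manifold where $s\ge s_0$, with $s_0$ large. Define
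\begin{equation}\label{eq:g0}
\theta=\vartheta-\sum_a\tilde\chi_aA^{(a)},\qquad g_0=\eta+\theta^2+\sum_a\tilde\chi_a\big(U_a|dy_a|^2+(V_a^{-1}-1)\theta^2\big).
\end{equation}
On $C_a$ the metric $g_0$ is the monopole $-dt_a^2+\gamma$. When we work in one cone we often write $(t,y)$ for $(t_a,y_a)$. Tensors supported in $\operatorname{supp}\chi_a$ are regarded, for each $t_a$, as compactly supported tensors on $X$.

From now on $\nabla,\Box,L,\B,\delta^*,\Rl$ without a subscript refer to $g_0$. Let $\Sigma_s$ be the level sets of $s$, and $u$ their future unit normal. Let $T$ be the multiple of $u$ with $Ts=1$. Pointwise norms and products $\langle\cdot,\cdot\rangle$ are taken in the Riemannian metric $e=g_0+2u^\flat\otimes u^\flat$. This metric is complete and of bounded geometry. On $C_a$ we have $T=\Gamma_a^{-1}\partial_{t_a}$, so $T$ and $e$ are parallel there. Everywhere $|\nabla T|+|\nabla e|\lesssim\tau^{-1}$.

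\subsection{Error terms}

\begin{definition}\label{def:O}
A tensor $f$ on $M$ belongs to $\Oc^{m,p}$ if, for all $j,k\ge0$ and $\epsilon>0$,
\[
|\nabla^k\nabla_T^jf|\lesssim_{j,k,\epsilon}\tau^{-p-j+\epsilon}\rho^{p-m-k}.
\]
An index $\infty$ stands for the intersection over all values of that index, and $\Oc^\infty=\Oc^{\infty,\infty}$. The class $\Oc^{m,p}_\eta$ of functions on $\{s\ge s_0\}\subset\R^{1+3}$ is defined in the same way with flat derivatives. A function of time belongs to $S^p$ if $|\partial_t^jc|\lesssim_{j,\epsilon}t^{-p-j+\epsilon}$.
\end{definition}

Thus $m$ is the rate of decay at $I^+$, where $\rho\sim\tau$, and $p$ is the rate at the faces $F_a$, where $\rho\sim1$. The classes decrease in both indices, and indices add under products. Also
\[
\nabla:\Oc^{m,p}\to\Oc^{m+1,p},\qquad\nabla_T:\Oc^{m,p}\to\Oc^{m+1,p+1}.
\]
Outside the cones $C_a(\delta)$ we have $\rho\sim\tau$. There the definition says that the components of $f$ in the coframe $(dt,dx,\theta)$ are symbols of order $-m+\epsilon$. An element of $\Oc^{m,p}$ lies in $\Oc^{m,\infty}$ if it vanishes on all $C_a(\delta)$, and in $\Oc^{\infty,p}$ if $\rho$ is bounded on its support. In particular $\Ric(g_0)\in\Oc^{3,\infty}$.

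An array $\varphi$ with entries in $\Oc_\eta^{m,p}$ defines, through the same coframe, a tensor $\chi_\infty\varphi\in\Oc^{m,p}$. On the support of $\chi_\infty$ we have $g_0-\eta-\theta^2\in\Oc^{1,0}$, and the connection coefficients are in $\Oc^{2,0}$. Therefore
\begin{equation}\label{eq:flat}
L(\chi_\infty\varphi)=\chi_\infty\Box_\eta\varphi+\Oc^{m+3,p},\qquad\B(\chi_\infty\varphi)=\chi_\infty\B_\eta\varphi+\Oc^{m+2,p}.
\end{equation}
Here $\Box_\eta,\B_\eta$ are the operators of the flat metric $\eta+d\psi^2$, acting on components. The first formula also holds for $\Box$ on one-forms.

The difference $\Ric(g_0+h)-\Ric(g_0)$ has the form $a(h)*\nabla^2h+b(h)*\nabla h*\nabla h$ with smooth $a,b$. So for $h\in\Oc^{1,1}$ and $k\in\Oc^{m,p}$ with $m,p\ge1$,
\begin{equation}\label{eq:expand}
\Ric(g_0+h+k)=\Ric(g_0+h)+\Rl k+\Oc^{m+3,p+1}.
\end{equation}
Likewise $\Box_{g_0+h}-\Box$ maps $\Oc^{m,p}$ to $\Oc^{m+3,p+1}$ for all $m,p$. The corresponding differences for $\B$ and $\delta^*$ map $\Oc^{m,p}$ to $\Oc^{m+2,p+1}$. Since $\nabla^2x^\mu\in\Oc^{2,0}$, we also have
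\begin{equation}\label{eq:boxx}
\Box_{g_0+h}x^\mu=\Box x^\mu-g_0^{-1}(\B h,dx^\mu)+\Oc^{3,1}.
\end{equation}

The sets $\{\tau\le R\}\subset M$ are compact, and compactly supported tensors lie in $\Oc^\infty$. We tacitly cut off each correction to the metric on such a set, so that all metrics stay uniformly close to $g_0$.

\section{Ansatz}\label{sec:ansatz}

The aim of this section is the following result.

\begin{theorem}\label{thm:ansatz}
There is a metric $\bar g$ on $M$ with $\Ric(\bar g)\in\Oc^\infty$ and
\begin{equation}\label{eq:gbar}
\bar g=g_0+h_1+k_\xi+\Oc^{2,2},\qquad\xi_a(t_a)=\kappa_a\log t_a+z_a.
\end{equation}
Here $h_1\in\Oc^{1,1}$ is defined in \eqref{eq:h1}, and $k_\xi\in\Oc^{1,2}$ in \eqref{eq:kxi}. Moreover, for all $j\ge0$,
\begin{equation}\label{eq:sharp}
|\nabla^j(\bar g-g_0)|\lesssim_j\tau^{-1}\rho^{1/2-j}.
\end{equation}
\end{theorem}
The absence of a factor $\tau^\epsilon$ in \eqref{eq:sharp} is needed in Section \ref{sec:linear}.

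\subsection{Set up}

\begin{lemma}[Model problem at $I^+$]\label{lem:outer}
Let $p\ge1$, $m\in\{p,p+1\}$ and $f\in\Oc_\eta^{m+2,p}$. Then $\Box_\eta\varphi=f$ has exactly one solution in $\Oc_\eta^{1,1}$, and this solution lies in $\Oc_\eta^{m,p}$.
\end{lemma}
\begin{proof}
\emph{Existence.} We take the advanced solution
\[
\varphi(t,x)=-\frac1{4\pi}\int_{\R^3}\frac{f(t+|z|,x+z)}{|z|}\,dz.
\]
Split $f=f_0+\sum_af_a$ with $f_a=(1-\bar\chi(s/s_0))\chi_af$, and split $\varphi$ accordingly.

The function $f_0$ is a symbol of order $-m-2+\epsilon$, and $\tau(t+|z|,x+z)\gtrsim\tau(t,x)+|z|$. Hence
\[
|\partial^\alpha\varphi_0|\lesssim\int(\tau+|z|)^{-m-2-|\alpha|+\epsilon}\,\frac{dz}{|z|}\lesssim\tau^{-m-|\alpha|+\epsilon}.
\]
Such a symbol lies in $\Oc_\eta^{m,m}\subset\Oc_\eta^{m,p}$.

Extend $f_a$ by zero to $\R^{1+3}$. The advanced fundamental solution is Lorentz invariant, so we may compute in the coordinates $(t,y)=(t_a,y_a)$. Fix $c\in(|v_a|,1)$. The set $\{t\ge-c|y|\}$ contains a conic neighbourhood of our domain, and on it $t+|y|\sim\tau$. A point $(t',y')$ contributes to $\varphi_a(t,y)$ only if $t'=t+|y-y'|$ and $|y'|\le2\delta t'$. This forces $t'\sim t+|y|$. Thus
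\[
|\partial_t^j\varphi_a|\lesssim\tau^{-p-j+\epsilon}\int_{|y'|\lesssim\tau}\frac{(1+|y'|)^{p-m-2}}{|y-y'|}\,dy'\lesssim\tau^{-p-j+2\epsilon}(1+|y|)^{p-m}.
\]
For spatial derivatives we use the interior estimate $|\partial_yw|\lesssim R^{-1}\sup|w|+R\sup|\Delta_yw|$, on balls whose radius $R$ is a small multiple of $1+|y|$. Apply it to $w=\partial_y^\alpha\partial_t^j\varphi_a$ and use $\Delta_y\varphi_a=\partial_t^2\varphi_a+f_a$. Since $R\lesssim\tau$, induction on $|\alpha|$ shows that each $\partial_y$ gains $(1+|y|)^{-1}$. This is the claim on $C_a$. Outside $C_a$ we have $1+|y|\sim\tau$, so $\varphi_a$ is a symbol of order $-m+\epsilon$ there.

\emph{Uniqueness.} Let $\varphi\in\Oc^{1,1}_\eta$ and $\Box_\eta\varphi=0$. Kirchhoff's formula bounds $|\varphi(t,x)|$ by the supremum of $|\varphi|+2R|\partial\varphi|$ over the sphere $\{t'=t+R,\ |x'-x|=R\}$. For large $R$ this sphere misses all the cones, so the bound is $O(R^{-1+\epsilon})$.
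\end{proof}

\begin{lemma}[Model problems at $F_a$]\label{lem:inner}
Let $0<\nu<1$, and let $f=O_*(\rho^{-2-\nu})$ be a tensor on $X$.
\begin{enumerate}
\item[a)] If $\Delta w=f$ and $w\to0$ at infinity, then $w=O_*(\rho^{-\nu})$. There is at most one such $w$, and we call it $\Delta^{-1}f$. It exists if $f$ has compact support.
\item[b)] Let $\nu>1/2$, and let $f$ be a symmetric two-tensor with $(f,Z_i)=0$ for all $i$. There is a unique $h=\Delta_L^{-1}f\in\dot H$ with $\Delta_Lh=f$ and $(h,\zeta_i)=0$. It satisfies $h=O_*(\rho^{-\nu})$.
\end{enumerate}
In both cases each seminorm of the solution is bounded by finitely many seminorms of $f$.
\end{lemma}
\begin{proof}
a) A computation gives
\[
\Delta\rho^{-\nu}=-\nu\rho^{-2-\nu}\,\frac{1-\nu+2/r}{1+1/(2r)}\le-\nu(1-\nu)\rho^{-2-\nu}.
\]
By Kato's inequality $\Delta|w|\ge-|f|$. The maximum principle yields $|w|\lesssim\rho^{-\nu}\sup\rho^{2+\nu}|f|$, which also proves uniqueness. On $\{r\ge1\}$ the equation is an elliptic system for the components of $w$ on $\R^3$. Its principal part is $V^{-1}\Delta_y$, and its coefficients of order one and zero are $O_*(\rho^{-2})$ and $O_*(\rho^{-3})$. Interior estimates on rescaled annuli, and on a fixed neighbourhood of $r=0$ in $X$, bound the derivatives. For compactly supported $f$ the Lax--Milgram lemma gives a solution in $\dot H$. It tends to zero by \eqref{eq:hardy} and interior estimates on unit balls.

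b) Since $\rho f\in L^2$, the tensor $f$ defines a bounded functional on $\dot H$. By \eqref{eq:coercive} we can solve weakly on the subspace $\{(h,\zeta_i)=0\}$. The $Z_i$ span a complement of it, and $Q(h,Z_i)=0=(f,Z_i)$. So $\Delta_Lh=f$. As before, $h$ is bounded and tends to zero. Then $|\Delta h|=|f-2\mathring Rh|\lesssim\rho^{-2-\nu}$, and the argument of a) applies.
\end{proof}

Both inverses are independent of time, so they commute with $\partial_t$. If $f\in\Oc^{p+2,p}$ is supported in $\operatorname{supp}\chi_a$, then $\rho^{-2}\lesssim t^\nu\rho^{-2-\nu}$ on its support. Taking $\nu$ small in a) gives
\begin{equation}\label{eq:roughinverse}
\Delta^{-1}f\in\Oc^{p,p}\quad\text{on }C_a.
\end{equation}

We define the \emph{obstruction} of a symmetric two-tensor $f$ on $M$ by
\[
\Pi_af(t_a)=\big((\chi_af,Z_i)\big)_{i=1,2,3}\in\R^3.
\]
Since $|Z_i|\lesssim\rho^{-2}$ and the volume of $X$ grows cubically,
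\begin{equation}\label{eq:Pi}
\Pi_a:\Oc^{m,p}\to S^{\min(p,m-1)}.
\end{equation}

\begin{lemma}[Solving away the error]\label{lem:parametrix}
Let $n\ge1$ and $f\in\Oc^{n+2,n}$, and suppose $\Pi_af\in S^{n+1}$ for all $a$. Then there is $k\in\Oc^{n,n}$ with $Lk-f\in\Oc^{n+3,n+1}$.
\end{lemma}
\begin{proof}
\emph{Step 1: $I^+$.} Apply Lemma \ref{lem:outer} to the components of $\chi_\infty f$. Call the solution $\varphi$, and set $k'=\chi_\infty\varphi\in\Oc^{n,n}$. By \eqref{eq:flat}, $f'=f-Lk'\in\Oc^{n+3,n}$. Integration by parts gives
\[
(\chi_aLk',Z_i)=-(\chi_a\partial_t^2k',Z_i)+(k',[\Delta,\chi_a]Z_i).
\]
The first term is in $S^{n+1}$ by \eqref{eq:Pi}. So is the second, because $[\Delta,\chi_a]Z_i\in\Oc^{4,\infty}$ is supported in a region of volume $O(t^3)$. Hence $c_a:=\Pi_af'\in S^{n+1}$.

\emph{Step 2: $F_a$.} The tensor $\chi_af'-c_a\cdot\zeta$ is orthogonal to the $Z_i$. Its $j$-th time derivative is $t^{-n-j+\epsilon}O_*(\rho^{-3})$. Lemma \ref{lem:inner} b), with $\nu$ close to $1$, gives
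\[
k_a=\chi_a\Delta_L^{-1}(\chi_af'-c_a\cdot\zeta)\in\Oc^{n+1,n}.
\]
In $Lk_a$ the time derivatives and the commutator with $\chi_a$ contribute terms in $\Oc^{n+3,n+2}$. Also $c_a\cdot\zeta\in\Oc^{\infty,n+1}$. So $Lk_a=\chi_a^2f'+\Oc^{n+3,n+1}$. Since $(1-\sum_a\chi_a^2)f'\in\Oc^{n+3,\infty}$, we can take $k=k'+\sum_ak_a$.
\end{proof}

\begin{lemma}[Gauge error]\label{lem:gauge}
Let $n\ge0$, and let $w\in\Oc^{n+1,n}$ be a one-form with $\Box w\in\Oc^{n+4,n+1}$. Then $w\in\Oc^{n+2,n+1}$.
\end{lemma}
\begin{proof}
We have
\[
\Delta(\chi_aw)=\chi_a\Box w+\chi_a\partial_t^2w+[\Delta,\chi_a]w\in\Oc^{n+3,n+1}.
\]
By uniqueness $\chi_aw=\Delta^{-1}\Delta(\chi_aw)$, so \eqref{eq:roughinverse} gives $w\in\Oc^{n+1,n+1}$. By \eqref{eq:flat}, the components of $\chi_\infty w$ now satisfy $\Box_\eta(\chi_\infty w)\in\Oc_\eta^{n+4,n+1}$. They lie in $\Oc_\eta^{1,1}$, so Lemma \ref{lem:outer} places them in $\Oc_\eta^{n+2,n+1}$. Finally $(1-\chi_\infty)w\in\Oc^{\infty,n+1}$.
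\end{proof}

\subsection{Starting conditions}

The linearised far field of the $b$-th monopole is
\[
\phi_b=U_b(|dy_b|^2-d\psi^2)+2A_b\odot d\psi.
\]
In its rest frame one checks that $\Box_\eta\phi_b=0$ and $\B_\eta\phi_b=0$. The part of these fields that was cut off in \eqref{eq:g0} is
\[
\phi=\sum_a\Big((1-\tilde\chi_a)U_a(|dy_a|^2-\theta^2)+2\tilde\chi_aA^{(a)}\odot\theta\Big).
\]
Its components are homogeneous of degree $-1$ and smooth across the axes. On $C_a$ they are those of $\sum_{b\ne a}\phi_b$, so $\Box_\eta\phi=0$ and $\B_\eta\phi=0$ there. Taylor expansion in the rest frame gives constant arrays $c$ and $c_l$, depending on $a$, with
\begin{equation}\label{eq:taylor}
\phi=t^{-1}c+t^{-2}y^lc_l+\phi'',\qquad\phi''\in\Oc_\eta^{1,3}\quad\text{on }C_a.
\end{equation}

We extend $c$ to a stationary solution of the linearised equations. We have $\Delta_L(\chi_\infty c)=O_*(\rho^{-3})$. This tensor is orthogonal to the $Z_i$, because the boundary term in Green's formula at $r=R$ is $O(R^{-1})$. Put
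\[
\tilde H_a=-\Delta_L^{-1}\Delta_L(\chi_\infty c)=O_*(\rho^{-1+\epsilon}),\qquad H_a=\chi_\infty c+\tilde H_a.
\]
Then $\Delta_LH_a=0$. The one-form $\B H_a$ tends to zero and satisfies $\Delta\B H_a=\B LH_a=0$. Therefore $\B H_a=0$, and so $\Rl H_a=0$. Define
\begin{equation}\label{eq:h1}
h_1=\chi_\infty\phi+\sum_a\chi_at_a^{-1}\tilde H_a,\qquad g_1=g_0+h_1.
\end{equation}
By construction $h_1\in\Oc^{1,1}$ and $|\nabla^jh_1|\lesssim_j\tau^{-1}\rho^{-j}$.

\begin{prop}\label{prop:start}
We have $\Ric(g_1)\in\Oc^{4,2}$, $\Box_{g_1}x^\mu\in\Oc^{3,1}$, and
\[
\Pi_a\Ric(g_1)=-2\pi^2\kappa_at_a^{-2}+S^3.
\]
\end{prop}
\begin{proof}
\emph{Step 1: outside the cones $C_a(2\delta)$.} Cover this region by finitely many conic sets with fibre coordinates $\psi$. On each of them $g_1$ equals $\eta+d\psi^2+\sum_b\phi_b$ plus a symbol of order $-2$. Since $\Box_\eta\phi_b=0$ and $\B_\eta\phi_b=0$, the tensor $\Ric(g_1)$ is a symbol of order $-4$, and $\Box_{g_1}x^\mu$ is a symbol of order $-3$.

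\emph{Step 2: linear terms on $C_a$.} Here
\begin{equation}\label{eq:h1cone}
h_1=t^{-1}H_a+t^{-2}\chi_\infty y^lc_l+\chi_\infty\phi''+\Oc^{2,\infty}.
\end{equation}
Put $F=\Delta_L(\chi_\infty y^lc_l)=O_*(\rho^{-2})$. Then
\begin{align*}
L(t^{-1}H_a)&=-2t^{-3}H_a=\chi_\infty\Box_\eta(t^{-1}c)+\Oc^{4,3},\\
L(t^{-2}\chi_\infty y^lc_l)&=\chi_\infty\Box_\eta(t^{-2}y^lc_l)+t^{-2}F,\\
L(\chi_\infty\phi'')&=\chi_\infty\Box_\eta\phi''+\Oc^{4,3}.
\end{align*}
As $\Box_\eta\phi=0$, we get $Lh_1=t^{-2}F+\Oc^{4,3}$. Next, $\B H_a=0$ gives $\B(t^{-1}H_a)=\chi_\infty\B_\eta(t^{-1}c)+\Oc^{3,2}$. Apply \eqref{eq:flat} to $\phi-t^{-1}c\in\Oc_\eta^{1,2}$ and use $\B_\eta\phi=0$. This gives $\B h_1\in\Oc^{3,2}$. Since $\Box x^\mu=0$ on $C_a$, the claim on $\Box_{g_1}x^\mu$ follows from \eqref{eq:boxx}.

\emph{Step 3: quadratic terms on $C_a$.} Let $F'$ be the coefficient of $\lambda^2$ in $\Ric(g_0+\lambda H_a)$. Then $F'=O_*(\rho^{-3+\epsilon})$, because $\nabla H_a=O_*(\rho^{-2+\epsilon})$. We have $h_1=t^{-1}H_a+\Oc^{1,2}$. So apart from $t^{-2}F'$, every nonlinear term is at least cubic, or contains a factor from $\Oc^{1,2}$, or contains a derivative of $t^{-1}$. Thus
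\begin{equation}\label{eq:ricg1}
\Ric(g_1)=t^{-2}\big(F'-\tfrac12F\big)+\delta^*\B h_1+\Oc^{4,3}\subset\Oc^{4,2}.
\end{equation}

\emph{Step 4: the obstruction.} The last term of \eqref{eq:ricg1} contributes an element of $S^3$, by \eqref{eq:Pi}. So does $\delta^*\B h_1$: since $\dv Z_i=0$, integration by parts leaves only a term with $d\chi_a$. In the remaining term we may replace $\chi_a$ by $1$, at the same cost.

Since $\Rl H_a=0$, the $\lambda^2$ term of the Bianchi identity for $g_0+\lambda H_a$ reads $\B F'=0$. As $Z_i=\nabla dy^i$ is trace free, $(F',Z_i)=-(\B F',dy^i)=0$. The boundary term in this integration by parts is $O(R^{-1+\epsilon})$. Finally, Appendix \ref{app:flux} shows that $(F,Z_i)=4\pi^2\kappa_a^i$.
\end{proof}

\subsection{Using inertial forces}

Given curves $\xi_a(t_a)\in\R^3$, define on $C_a$ the one-form
\[
Y_a=\xi_a\cdot dy-(\dot\xi_a\cdot y)\,dt.
\]
It satisfies $\delta^*Y_a=\xi_a\cdot Z-(\ddot\xi_a\cdot y)\,dt^2$. Put
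\begin{equation}\label{eq:kxi}
k_\xi=2\sum_a\big(\delta^*(\chi_aY_a)-\chi_a\,\xi_a\cdot Z\big)=2\sum_a\big(d\chi_a\odot Y_a-\chi_a(\ddot\xi_a\cdot y_a)\,dt_a^2\big).
\end{equation}
The right hand side is pure gauge for the flat metric. Near the axis it is the uniform field of Section \ref{sec:heuristic}.

\begin{lemma}\label{lem:inertial}
Let $n\ge2$ and $\xi_a\in S^{n-2}$. Then $k_\xi\in\Oc^{n-1,n}$, $\Rl k_\xi\in\Oc^{n+2,n}$, and
\[
\Pi_a\Rl k_\xi=-2\pi^2\ddot\xi_a+S^{n+1}.
\]
\end{lemma}
\begin{proof}
The first claim follows from the second expression in \eqref{eq:kxi}, since $Y_a\in\Oc^{n-2,n-2}$ and $d\chi_a\in\Oc^{1,\infty}$. For the others we use the first expression. On $C_a$ the metric is Ricci flat, so $\Rl\delta^*=0$. The tensor $\xi_a\cdot Z\in\Oc^{n,n-2}$ is annihilated by $\B$ and by $\Delta_L$. Hence $\Rl(\xi_a\cdot Z)=\frac12\ddot\xi_a\cdot Z$, and
\[
\Rl k_\xi=-\sum_a\chi_a\,\ddot\xi_a\cdot Z+\Oc^{n+2,\infty}.
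\]
We conclude by \eqref{eq:Pi} and $(\chi_a^2Z_i,Z_j)=2\pi^2\delta_{ij}+S^1$.
\end{proof}

\subsection{Improvements}

\begin{lemma}\label{lem:step}
Let $n\ge2$, $g_{n-1}\in g_0+\Oc^{1,1}$ and $\Ric(g_{n-1})\in\Oc^{n+2,n}$. Let $\xi_a\in S^{n-2}$ satisfy
\begin{equation}\label{eq:ODE}
2\pi^2\ddot\xi_a=\Pi_a\Ric(g_{n-1})\mod S^{n+1}.
\end{equation}
Then there is $g_n\in g_{n-1}+k_\xi+\Oc^{n,n}$ with $\Ric(g_n)\in\Oc^{n+3,n+1}$.
\end{lemma}
\begin{proof}
By \eqref{eq:expand},
\[
f:=\Ric(g_{n-1}+k_\xi)=\Ric(g_{n-1})+\Rl k_\xi+\Oc^{n+2,n+1}.
\]
Lemma \ref{lem:inertial}, \eqref{eq:Pi} and \eqref{eq:ODE} give $f\in\Oc^{n+2,n}$ and $\Pi_af\in S^{n+1}$. By Lemma \ref{lem:parametrix} there is $k\in\Oc^{n,n}$ with $Lk=2f+\Oc^{n+3,n+1}$. Set $g_n=g_{n-1}+k_\xi+k$ and $w=\B k\in\Oc^{n+1,n}$. Then \eqref{eq:identities} and \eqref{eq:expand} give
\begin{equation}\label{eq:soliton}
\Ric(g_n)=\delta^*w+\Oc^{n+3,n+1}.
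\end{equation}
In particular $\Ric(g_n)\in\Oc^{n+2,n}$, so $(\B_{g_n}-\B)\Ric(g_n)\in\Oc^{n+4,n+1}$. Also $\Ric(g_0)w\in\Oc^{n+4,\infty}$. The Bianchi identity becomes
\[
0=\B_{g_n}\Ric(g_n)=\tfrac12\Box w+\Oc^{n+4,n+1}.
\]
By Lemma \ref{lem:gauge}, $w\in\Oc^{n+2,n+1}$. Inserting this into \eqref{eq:soliton} proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ansatz}]
By Proposition \ref{prop:start}, Lemma \ref{lem:step} applies with $n=2$ and $\xi_a=\kappa_a\log t_a+z_a\in S^0$. For $n\ge3$ we have $\Pi_a\Ric(g_{n-1})\in S^n$, and we solve \eqref{eq:ODE} by integrating twice from infinity. This defines all $g_n$, with $g_n-g_{n-1}\in\Oc^{n-1,n}$. If $R_n\to\infty$ fast enough, the usual asymptotic summation
\[
\bar g=g_1+\sum_{n\ge2}\big(1-\bar\chi(\tau/R_n)\big)(g_n-g_{n-1})
\]
gives $\bar g-g_n\in\Oc^{n,n+1}$ for every $n\ge1$. Then \eqref{eq:gbar} holds, and $\Ric(\bar g)\in\Oc^{n+2,n+1}$ for every $n$. The bound \eqref{eq:sharp} holds for $h_1$. It also holds for every element of $\Oc^{1,2}$, because $\tau^{-3/2}\rho\lesssim\tau^{-1}\rho^{1/2}$.
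\end{proof}

\subsection{Harmonic coordinates and proper times}

The next two lemmas hold for every metric $g\in\bar g+\Oc^\infty$.

\begin{lemma}\label{lem:coordinates}
Part c) of Theorem \ref{thm:main} holds for $g$.
\end{lemma}
\begin{proof}
Take $\xi_a$ as in \eqref{eq:gbar}. Write $Y_a=Y_{a\mu}dx^\mu$, raise the index with $\eta$, and put
\[
\mathbf x^\mu=x^\mu+\sum_a\chi_aY_a^\mu\in x^\mu+\Oc^{0,0}.
\]
On the $a$-th axis $\mathbf t_a=t_a$ and $\mathbf y_a=\xi_a(t_a)$, as required. By \eqref{eq:identities} and \eqref{eq:kxi},
\[
\B k_\xi=\sum_a\Box(\chi_aY_a)+\Oc^{3,\infty}=\sum_a\Box(\chi_aY_{a\mu})\,dx^\mu+\Oc^{3,\infty}.
\]
For the second equality, note that $dt$ is parallel on $C_a$, that $\Box dy^i=0$, and that $\nabla dy^i=Z_i$ has no time components. So the only cross term contains $d\chi_a$. We have $\Box(\chi_aY_{a\mu})\in\Oc^{2,2}$ and $g_0^{-1}(dx^\mu,dx^\nu)=\eta^{\mu\nu}+\Oc^{1,0}$. Hence \eqref{eq:boxx}, \eqref{eq:gbar} and Proposition \ref{prop:start} give
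\[
\Box_gx^\mu=-\sum_a\Box(\chi_aY_a^\mu)+\Oc^{3,1}.
\]
Since $\Box_g-\Box$ maps $\Oc^{0,0}$ to $\Oc^{3,1}$, we obtain $\Box_g\mathbf x^\mu\in\Oc^{3,1}$.

For uniqueness let $f\in\Oc^{0,0}$ with $\Box_gf\in\Oc^{3,1}$. Then $df\in\Oc^{1,0}$ and $\Box df\in\Oc^{4,1}$. Lemma \ref{lem:gauge} with $n=0$ gives $|df|\lesssim\tau^{-1+\epsilon}\rho^{-1}$. Integrate first outside the cones, and then along the slices into them. This shows that $f$ is a constant plus $O(\tau^{-1+2\epsilon})$.
\end{proof}

\begin{lemma}\label{lem:proper}
For each $a$ there is a function $t_a'$, with $t_a'-t_a$ bounded and in $\Oc^{0,1}$, whose $g$-Hessian is $O(\tau^{-3/2})$ outside $\bigcup_{b\ne a}C_b$.
\end{lemma}
\begin{proof}
On $C_a$ we have $g-g_0=t^{-1}H_a+\Oc^{1,2}$, by \eqref{eq:gbar} and \eqref{eq:h1cone}. Put $\beta=H_a(\partial_t,\cdot)$. The formula for the Christoffel symbols gives $\operatorname{Hess}_gt=t^{-1}\delta^*\beta+\Oc^{2,2}$.

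Since $\partial_t$ is parallel, $\Delta\beta=0$. The forms $dt$, $dy^i$ and $K^\flat$ are also annihilated by $\Delta$. Let the indices $0$ and $4$ refer to $dt$ and $\theta$. Then $\beta-c_{00}\,dt-c_{0i}\,dy^i-c_{04}K^\flat$ tends to zero, so it vanishes by Lemma \ref{lem:inner} a). As $K$ is Killing, $\delta^*\beta=c_{0i}Z_i$.

The function $t_a'=t_a-\chi_ac_{0i}y_a^i/t_a$ therefore has its Hessian in $\Oc^{2,2}$ on $C_a$. Outside all the cones $t_a'=t_a$, and the connection coefficients of $g$ are $O(\tau^{-2+\epsilon})$.
\end{proof}

\section{Scattering solutions}\label{sec:scattering}

We look for $g=\bar g+k$ in wave map gauge relative to $\bar g$ \cite{CB09,DeT83}. That is, we solve
\begin{equation}\label{eq:reduced}
\Ric(g)=\delta_g^*W,\qquad W_\mu=g_{\mu\lambda}g^{\alpha\beta}\big(\Gamma(g)-\Gamma(\bar g)\big)^\lambda_{\alpha\beta},
\end{equation}
and show afterwards that $W=0$. Write $\bar L=L_{\bar g}$. The linearisation of $W$ at $k=0$ is $\B_{\bar g}k$, so \eqref{eq:reduced} takes the form
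\begin{equation}\label{eq:k}
\bar Lk+(g^{\mu\nu}-\bar g^{\mu\nu})\nabla_\mu\nabla_\nu k+\mathcal Q(k,\nabla k)=f
\end{equation}
with $f=2\Ric(\bar g)$. The function $\mathcal Q$ is smooth for small $k$ and vanishes to second order at zero. It is at most quadratic in $\nabla k$, and its coefficients have bounded derivatives of all orders.

Let $k_R$ be the solution of \eqref{eq:k} with the compactly supported source
\[
f_R=2\bar\chi(\tau/R)\Ric(\bar g)
\]
that vanishes for large $s$. We use the standard local theory of quasilinear wave systems with scalar principal part \cite{CB09}. The solution $k_R$ is smooth and unique, and hence circle invariant. It has compact support on each slice. It extends to the past, with all higher Sobolev norms controlled, as long as $\sum_{i\le7}\|\nabla^ik_R\|_{L^2(\Sigma_s)}$ stays small.

\section{Linear theory}\label{sec:linear}

Write $d\mathrm{vol}_{g_0}=ds\,d\mu_s$. Integrals and norms $\|\cdot\|$ refer to $L^2(\Sigma_s,d\mu_s)$, and $\nabla^\Sigma$ denotes derivatives tangent to $\Sigma_s$. On $C_a$ the measure $d\mu_s$ is a constant multiple of the volume form of $X$. The main estimate is the following.

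\begin{prop}\label{prop:linear}
There are $C$ and $s_*$ such that the following holds. Let $k$ be a symmetric two-tensor with compact support in $\{s\ge\underline s\}$, where $\underline s\ge s_*$. Then, for $s\ge\underline s$,
\[
\|k\|(s)+\|\nabla k\|(s)\le Cs\int_s^\infty(s'/s)^C\,\|\bar Lk\|(s')\,ds'.
\]
\end{prop}

By \eqref{eq:sharp} we can write
\begin{equation}\label{eq:Lbar}
\bar L=\bar g^{\mu\nu}\nabla_\mu\nabla_\nu+\Vc+B\cdot\nabla+B',\qquad\Vc=2\sum_a\chi_a^2\mathring R_{g_0},
\end{equation}
where all coefficients have bounded derivatives and
\begin{equation}\label{eq:coefficients}
|\bar g^{-1}-g_0^{-1}|+\rho\,|\nabla\bar g^{-1}|+\rho\,|B|+\rho^2|B'|\lesssim\tau^{-1}\rho^{1/2}.
\end{equation}
The potential $\Vc$ is symmetric for $e$, and $|\nabla_T\Vc|\lesssim s^{-4}$.

\subsection{Energy fluxes}

Let $G^{\mu\nu}$ be symmetric, with
\begin{equation}\label{eq:G}
|G-g_0^{-1}|\le\tfrac1{10},\qquad|\nabla G|\le As^{-1}.
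\end{equation}
For a tensor valued one-form $\omega$ define
\[
J^\mu=G^{\mu\nu}\langle\omega_\nu,\omega_T\rangle-\tfrac12T^\mu G^{\alpha\beta}\langle\omega_\alpha,\omega_\beta\rangle,\qquad E[\omega]=-\int J^\mu\partial_\mu s.
\]
The integrand of $E[\omega]$ differs from $\frac12|\omega|^2$ by at most $\frac32|G-g_0^{-1}||\omega|^2$. The derivatives of $G$, $T$ and $e$ are $O(s^{-1})$. So the divergence theorem gives
\begin{equation}\label{eq:flux}
-\frac d{ds}E[\omega]=\int\Big(\langle G^{\mu\nu}\nabla_\mu\omega_\nu,\omega_T\rangle+G^{\mu\nu}T^\lambda\langle\omega_\nu,\nabla_\mu\omega_\lambda-\nabla_\lambda\omega_\mu\rangle\Big)+O(s^{-1}\|\omega\|^2).
\end{equation}
Put $\|\Psi\|_\Hc=\|\nabla\Psi\|+s^{-1}\|\Psi\|$. Applying \eqref{eq:hardy} to each $\chi_a\Psi$ gives
\begin{equation}\label{eq:hardyslice}
\|\rho^{-1}\Psi\|\lesssim\|\nabla^\Sigma\Psi\|+s^{-1}\|\Psi\|.
\end{equation}

\begin{lemma}\label{lem:energy}
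Assume \eqref{eq:G}. Let $\Psi$ be a tensor that decays rapidly at spatial infinity, with
\[
\|G^{\mu\nu}\nabla_\mu\nabla_\nu\Psi\|\le As^{-1}\|\Psi\|_\Hc+F(s).
\]
There is $C$, depending only on $A$, $g_0$ and the type of $\Psi$, such that for $s\le s_2$
\[
\|\Psi\|_\Hc(s)\le C(s_2/s)^C\|\Psi\|_\Hc(s_2)+C\int_s^{s_2}(s'/s)^CF(s')\,ds'.
\]
\end{lemma}
\begin{proof}
Take $\omega=\nabla\Psi$ in \eqref{eq:flux}. The second term of the integrand contains the curvature of $g_0$ contracted with $T$. This vanishes on the cones and is $O(\tau^{-3})$ elsewhere. So $\mathcal E=E[\nabla\Psi]+s^{-2}\|\Psi\|^2\sim\|\Psi\|_\Hc^2$ satisfies $-\mathcal E'\lesssim s^{-1}\mathcal E+F\mathcal E^{1/2}$. Gr\"onwall's inequality gives the claim.
\end{proof}

\subsection{Kernel elements}

\begin{lemma}\label{lem:modes}
For each $a$ and $i$ there is $\bar Z=\bar Z_{a,i}\in\chi_aZ_i+\Oc^{2,1}$, supported in $\operatorname{supp}\chi_a$, with
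\begin{gather}
\|\bar Z\|+\|\rho^{1/2}\nabla\bar Z\|\lesssim1,\qquad\|\nabla_T\bar Z\|\lesssim s^{-1},\label{eq:Z1}\\
\|\bar L\bar Z\|\lesssim s^{-2},\qquad\|\rho(\Delta+\Vc)\bar Z\|\lesssim s^{-1}.\label{eq:Z2}
\end{gather}
\end{lemma}
\begin{proof}
We work on $C_a$. For a one-form $f\in\Oc^{p+2,p}$ put $w=\chi_a\Delta^{-1}(\chi_af)$. By \eqref{eq:roughinverse}, $w\in\Oc^{p,p}$ and
\[
\Box_{\bar g}w=f+\Oc^{p+2,p+2}+\Oc^{p+3,p+1}.
\]
The first error comes from $\partial_t^2$ and the cutoffs, and the second from $\Box_{\bar g}-\Box$.

Since $\Box dy^i=0$, we have $\Box_{\bar g}dy^i\in\Oc^{3,1}$. Removing this with $p=1$ leaves an error in $\Oc^{3,3}+\Oc^{4,2}$. We remove its second part with $p=2$. The result is $Y\in dy^i+\Oc^{1,1}$ with $\Box_{\bar g}Y\in\Oc^{3,3}$.

Set $\bar Z=\chi_a\delta^*_{\bar g}Y\in\chi_aZ_i+\Oc^{2,1}$. As $\Ric(\bar g)\in\Oc^\infty$, the identities \eqref{eq:identities} give
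\[
\bar L\bar Z=\chi_a\delta^*_{\bar g}\Box_{\bar g}Y+\Oc^{4,\infty}\subset\Oc^{4,3}.
\]
Since $Z_i$ is time independent, $\nabla_T\bar Z\in\Oc^{3,2}$ and $\nabla_T^2\bar Z\in\Oc^{4,3}$. Also $|\nabla^j\bar Z|\lesssim\rho^{-7/4-j}$, with no loss in $s$.

On $\Sigma_s\cap C_a$ we have $\|\rho^{-1}\|\lesssim s^{1/2}$ and $\|1\|\lesssim s^{3/2}$, and $\|\rho^{-q}\|\lesssim1$ for $q>3/2$. This gives \eqref{eq:Z1} and $\|\bar L\bar Z\|\lesssim s^{-5/2+\epsilon}$. Finally, by \eqref{eq:Lbar} and \eqref{eq:coefficients},
\[
(\Delta+\Vc)\bar Z=\bar L\bar Z+\partial_t^2\bar Z+O(s^{-1}\rho^{-13/4})=O(s^{-3+\epsilon}\rho^{-1}+s^{-1}\rho^{-13/4}),
\]
which gives the last estimate.
\end{proof}

\subsection{Combining the estimates}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
We use \eqref{eq:flux} with $G=\bar g^{-1}$. A dot now denotes $d/ds$.

\emph{Step 1: decomposition.} The matrices $(\bar Z_{a,i},\zeta_j)$ tend to the identity. So for large $s$ we can write uniquely
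\[
k=k'+q\bar Z,\qquad q\bar Z=\sum_{a,i}q^{a,i}(s)\bar Z_{a,i},
\]
with $(k',\zeta_j)=0$ in every cone. Put
\[
\omega=\nabla k-q\nabla\bar Z=\nabla k'+ds\otimes\dot q\bar Z,\qquad\Nc=\|\omega\|+s^{-1}\|k'\|+s^{-1}|q|.
\]
The tangential part of $\omega$ is $\nabla^\Sigma k'$. Differentiating the orthogonality condition gives $(\omega_T,\zeta_j)=(\dot q\bar Z,\zeta_j)$. Together with \eqref{eq:hardyslice} and \eqref{eq:Z1} this yields
\begin{equation}\label{eq:controlled}
|\dot q|+\|\nabla k'\|+\|\rho^{-1}k'\|\lesssim\Nc,\qquad\|k\|+\|\nabla k\|\lesssim s\Nc.
\end{equation}

\emph{Step 2: coercivity.} Define
\[
\mathcal E=E[\omega]-\tfrac12\int\langle\Vc k',k'\rangle+\Lambda s^{-2}\big(\|k'\|^2+|q|^2\big).
\]
Integration by parts gives $\|\chi_a\nabla^\Sigma k'\|^2=\|\nabla^\Sigma(\chi_ak')\|^2+O(s^{-2}\|k'\|^2)$. Applying \eqref{eq:coercive} to each $\chi_ak'$, we obtain $c>0$ with
\[
\|\nabla^\Sigma k'\|^2-\int\langle\Vc k',k'\rangle\ge c\|\nabla^\Sigma k'\|^2-Cs^{-2}\|k'\|^2.
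\]
Moreover $E[\omega]=\frac12\|\omega\|^2(1+O(s^{-1/2}))$. So $\mathcal E\sim\Nc^2$ if $\Lambda$ and $s_*$ are large.

\emph{Step 3: divergence and curl of $\omega$.} By \eqref{eq:Lbar},
\[
G^{\mu\nu}\nabla_\mu\omega_\nu=\bar Lk-\Vc k'-\Big(q\bar L\bar Z+B\cdot\omega+B'k'+\dot q\,G^{\mu\nu}\partial_\mu s\nabla_\nu\bar Z\Big).
\]
The bracket has norm $O(s^{-1}\Nc)$, by \eqref{eq:coefficients}, Lemma \ref{lem:modes} and \eqref{eq:controlled}. For its last term we use that the $g_0$-gradient of $s$ is a multiple of $T$. Next,
\[
T^\lambda(\nabla_\mu\omega_\lambda-\nabla_\lambda\omega_\mu)=\dot q\nabla_\mu\bar Z+\Big(T^\lambda[\nabla_\mu,\nabla_\lambda]k'-\dot q\,\partial_\mu s\nabla_T\bar Z\Big),
\]
and again the bracket has norm $O(s^{-1}\Nc)$. In $\dot q\,G^{\mu\nu}\langle\omega_\nu,\nabla_\mu\bar Z\rangle$ we may replace $G$ by $g_0^{-1}$ and drop the normal components. By \eqref{eq:coefficients} and \eqref{eq:Z1} this changes the integral by $O(s^{-1}\Nc^2)$. Hence \eqref{eq:flux} becomes
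\[
-\frac d{ds}E[\omega]=\int\Big(\langle\nabla^\Sigma k',\dot q\nabla^\Sigma\bar Z\rangle-\langle\Vc k',\omega_T\rangle\Big)+O\big(s^{-1}\Nc^2+\Nc\|\bar Lk\|\big).
\]

\emph{Step 4: cancellation.} Since $\nabla_Tk'=\omega_T-\dot q\bar Z$,
\[
\frac d{ds}\,\frac12\int\langle\Vc k',k'\rangle=\int\langle\Vc k',\omega_T-\dot q\bar Z\rangle+O(s^{-1}\Nc^2).
\]
We add the last two identities. The terms $\langle\Vc k',\omega_T\rangle$ cancel. After an integration by parts, the remaining main term is
\[
-\int\langle k',\dot q(\Delta+\Vc)\bar Z\rangle=O\big(|\dot q|\,\|\rho^{-1}k'\|\,\|\rho(\Delta+\Vc)\bar Z\|\big)=O(s^{-1}\Nc^2).
\]
The derivative of the $\Lambda$ term is $O(s^{-1}\Nc^2)$, by \eqref{eq:controlled}. Altogether
\[
|\dot{\mathcal E}|\lesssim s^{-1}\mathcal E+\mathcal E^{1/2}\|\bar Lk\|.
\]
As $\mathcal E$ vanishes for large $s$, Gr\"onwall's inequality and \eqref{eq:controlled} finish the proof.
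\end{proof}

\section{Non-linear theory}\label{sec:nonlinear}

Write $\mathcal X_j(s)=\sum_{i\le j}\|\nabla^ik\|(s)$. The derivatives include normal ones.

\subsection{Uniform boundedness}

\begin{lemma}\label{lem:bootstrap}
Let $J\ge6$, and let $\ell$ be large depending on $J$. There is $s_{J,\ell}$, independent of $R$, such that $k=k_R$ exists on $\{s\ge s_{J,\ell}\}$ and satisfies $\mathcal X_{J+1}\le s^{-\ell}$ there.
\end{lemma}
\begin{proof}
The bound holds for large $s$, where $k=0$. Assume that it holds on $[\underline s,\infty)$; we improve it there. No constant below depends on $R$ or $\underline s$.

The slices are four dimensional with uniformly bounded geometry, so $H^3\subset L^\infty$ uniformly. Hence $G=g^{-1}$ satisfies \eqref{eq:G}, with $A$ independent of $\ell$. We have $\|\nabla^jf_R\|\lesssim_{j,\ell}s^{-2\ell}$. So \eqref{eq:k} gives $\|\bar Lk\|\lesssim s^{-2\ell}$. For large $\ell$, Proposition \ref{prop:linear} yields
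\[
\mathcal X_1\lesssim s^{2-2\ell}.
\]

Now let $1\le j\le J$. Apply $\nabla^j$ to \eqref{eq:k}, using \eqref{eq:Lbar}, and commute derivatives. The linear terms with $j+1$ derivatives of $k$ have coefficients $\nabla\bar g^{-1}$ or $B$, which are $O(s^{-1})$. The linear terms of lower order, including those from the curvature of $g_0$, have bounded coefficients. Each nonlinear term outside the principal part is a product in which no factor has more than $J+1$ derivatives. At most one factor has more than $J/2+1\le J-2$ derivatives, so all the others can be bounded in $L^\infty$. Therefore
\[
\|g^{\mu\nu}\nabla_\mu\nabla_\nu\nabla^jk\|\le C_J\big(s^{-1}\|\nabla^{j+1}k\|+\mathcal X_j+\mathcal X_{J+1}^2\big)+\|\nabla^jf_R\|.
\]
We apply Lemma \ref{lem:energy} to $\Psi=\nabla^jk$. Its exponent depends on $J$ but not on $\ell$. So for large $\ell$, the bound $\mathcal X_j\lesssim s^{j+1-2\ell}$ implies $\mathcal X_{j+1}\lesssim s^{j+2-2\ell}$. By induction
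\[
\mathcal X_{J+1}\le C_{J,\ell}\,s^{J+2-2\ell}\le\tfrac12s^{-\ell},
\]
provided $\ell>J+2$ and $s\ge s_{J,\ell}$. A continuity argument completes the proof.
\end{proof}

\subsection{Passing to the limit}

\begin{prop}\label{prop:exact}
For some $s_1$ there is $g\in\bar g+\Oc^\infty$ on $\{s\ge s_1\}$ with $\Ric(g)=0$.
\end{prop}
\begin{proof}
\emph{Step 1: compactness.} Fix an $\ell_0$ that is admissible for $J=6$, and a large $s_1\ge s_{6,\ell_0}$. All $k_R$ exist on $\{s\ge s_1\}$. For any other admissible pair $(J,\ell)$, Lemma \ref{lem:bootstrap} bounds $\mathcal X_{J+1}$ for $s\ge s_{J,\ell}$. Persistence of regularity bounds it on $[s_1,s_{J,\ell}]$, uniformly in $R$. So a subsequence converges in $C^\infty_{\rm loc}$ as $R\to\infty$. The limit $k$ solves \eqref{eq:k} with $f=2\Ric(\bar g)$, and $\mathcal X_j\lesssim_{j,\ell}s^{-\ell}$ for all $j$ and $\ell$.

\emph{Step 2: spacelike infinity.} Where $|x|\le20t$ we have $\tau\sim s$, so Step 1 gives rapid decay in $\tau$. For the remaining region consider, for large $R$,
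\[
\Omega_R=\{s_1\le t\le R/4,\ t+|x|/2\ge R\}.
\]
On this set $s=t$, $\Vc=0$ and $\rho\sim\tau\ge R$. Its lateral boundary is a spacelike past boundary, so the flux through it has the favourable sign for a backward estimate. Thus Lemma \ref{lem:energy} holds with norms taken over $\Sigma_s\cap\Omega_R$.

By Step 1 we may regard \eqref{eq:k} as a linear equation for $k$. On $\Omega_R$ it gives
\[
|g^{\mu\nu}\nabla_\mu\nabla_\nu\nabla^jk|\lesssim_js^{-1}|\nabla^{j+1}k|+s^{-2}\sum_{i\le j}|\nabla^ik|+|\nabla^jf|.
\]
The norms of $\nabla^jf$, and of the data at $t=R/4$, decay faster than every power of $R$. Lemma \ref{lem:energy} loses only a power of $R$ that depends on $j$. By induction on $j$, all norms $\|\nabla^jk\|_{L^2(\Sigma_s\cap\Omega_R)}$ decay rapidly in $R$. At a point with $|x|\ge20t$ we take $R=|x|/4$ and use the Sobolev inequality on a unit ball. This proves $k\in\Oc^\infty$.

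\emph{Step 3: the gauge condition.} It follows that $W$ and $\Ric(g)=\delta^*_gW$ lie in $\Oc^\infty$. By \eqref{eq:identities}, $\Box_gW+\Ric(g)W=0$. The metric $g$ satisfies \eqref{eq:sharp}, so
\[
|g^{\mu\nu}\nabla_\mu\nabla_\nu W|\lesssim s^{-1}\big(|\nabla W|+\rho^{-1}|W|\big).
\]
By \eqref{eq:hardyslice} and Lemma \ref{lem:energy}, $\|W\|_\Hc(s)\le C(s_2/s)^C\|W\|_\Hc(s_2)$. The right hand side tends to zero as $s_2\to\infty$. Hence $W=0$ and $\Ric(g)=0$.
\end{proof}

\subsection{Geodesic completeness}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part a) follows from Theorem \ref{thm:ansatz} and Proposition \ref{prop:exact}. Part c) is Lemma \ref{lem:coordinates}. It remains to prove b).

By \eqref{eq:g0}, covectors $\alpha$ pulled back from Minkowski space satisfy $g_0^{-1}(\alpha,\alpha)\le\eta^{-1}(\alpha,\alpha)$. After increasing $s_1$, the forms $ds$ and $dt_a'$ are therefore bounded and uniformly timelike for $g$. So along every future directed causal curve $c$, with a dot for the derivative in its parameter,
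\begin{equation}\label{eq:causal}
\dot s\sim\dot t_a'\sim|\dot c|.
\end{equation}
Since $e$ is complete, the slices $\Sigma_s$ are complete Cauchy hypersurfaces.

Let $c$ be a future inextendible, affinely parametrised causal geodesic. It has infinite $e$-length. By \eqref{eq:causal}, all $t'_a$ tend to infinity along $c$, and eventually they are comparable to $\tau$.

Let $m:\R^N\to\R$ be the convolution of $\min(x_1,\dots,x_N)$ with a nonnegative mollifier supported in the unit ball. Then $m$ is concave, $\partial_am\ge0$ and $\sum_a\partial_am=1$. Moreover $\partial_am=0$ where $x_a>\min_bx_b+2$. Put $\Theta=m(t_1',\dots,t_N')\circ c$. Then $\dot\Theta\sim|\dot c|$, and eventually $\Theta\sim\tau$.

By \eqref{eq:delta}, at late times $\partial_am$ vanishes on $C_b$ for $b\ne a$. Concavity and Lemma \ref{lem:proper} give
\[
\ddot\Theta\le\sum_a\partial_am\cdot(\operatorname{Hess}_gt_a')(\dot c,\dot c)\le C\Theta^{-3/2}\dot\Theta^2.
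\]
Dividing by $\dot\Theta$ and integrating shows that $\dot\Theta$ is bounded. Since $\Theta\to\infty$, the affine parameter is unbounded.
\end{proof}

\appendix

\section{The kernel of the Lichnerowicz Laplacian}\label{app:kernel}

We prove Lemma \ref{lem:kernel}. For $\alpha\in\R^3$, Bochner's formula gives $|\alpha\cdot Z|^2=\frac12|\alpha|^2\Delta V^{-1}$. Hence
\[
\|\alpha\cdot Z\|_{L^2}^2=\pi|\alpha|^2\lim_{r\to\infty}4\pi r^2\partial_rV^{-1}=2\pi^2|\alpha|^2.
\]
In particular the $Z_i$ are linearly independent.

On the components of $h$ that involve $dt$, and on the $\gamma$-trace, $\Delta_L$ acts as $\Delta$. There $Q$ is positive definite. For trace free tensors we use the correspondence of Hawking and Pope \cite{HP78}. Orient $X$ so that the parallel, circle invariant K\"ahler forms
\[
\omega_i=\theta\wedge dy^i-\sigma V*dy^i
\]
are self-dual. Contraction identifies $\Lambda^+\otimes\Lambda^-$ with the trace free symmetric tensors, so $h=\sum_i\omega_i\circ\alpha_i$ with invariant anti-self-dual forms $\alpha_i$. This identification is parallel, and it carries $-\Delta_L$ to the Hodge Laplacian on each $\alpha_i$. Thus $Q(h)$ is a positive multiple of $\sum_i\|d\alpha_i\|_{L^2}^2$, and $Q\ge0$.

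Let $\alpha\in\dot H$ be closed and anti-self-dual. It is smooth and tends to zero at infinity. Write $\alpha=\theta\wedge\beta+\sigma V*\beta$ with $\beta=\iota_K\alpha$. By Cartan's formula $\beta$ is closed on $X\cong\R^4$. So $\beta=df$ for a smooth invariant function $f$, and
\[
0=d\alpha=\sigma\Delta_y(Vf)\,dy^1\wedge dy^2\wedge dy^3\qquad\text{on }\{r>0\}.
\]
The norm $|\alpha|$ is a constant multiple of $|\partial_yf|$, so $f=o(r)$ at infinity. Also $Vf=O(r^{-1})$ at the origin. Hence $Vf=c_1+c_2/r$, and $df$ is a multiple of $dV^{-1}$. The null space of $Q$ therefore has dimension at most three, and the $Z_i$ span it.

The curvature is $O(\rho^{-3})$. By \eqref{eq:hardy} and Rellich's theorem, $(\mathring Rh,h)$ is a compact form on $\dot H$. So $Q$ is coercive on every closed complement of its null space, which gives \eqref{eq:coercive}.

\section{Flux computation}\label{app:flux}

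We show that $(F,Z_i)=4\pi^2\kappa_a^i$, where $F=\Delta_L(\chi_\infty y^lc_l)$. By \eqref{eq:taylor}, $c_l$ is the value of $\partial_l\phi$ at $(t,y)=(1,0)$ in the rest frame of the $a$-th monopole. All derivatives of $\phi$ below are evaluated at this point. The indices $0$ and $4$ refer to $dt$ and $\theta$.

The components of $Z_i$ are the negatives of the connection coefficients with upper index $i$. So, for a constant symmetric array $b$,
\[
\langle b,Z_i\rangle=-b_{ik}\partial_kU+\tfrac12(b_{kk}-b_{44})\partial_iU+\sigma_a\varepsilon_{ijk}b_{j4}\partial_kU+O_*(r^{-3}).
\]
The leading part is homogeneous of degree $-2$, and $y^lc_l$ is homogeneous of degree $1$. Green's formula gives
\[
(F,Z_i)=2\pi\lim_{R\to\infty}\int_{|y|=R}\frac3R\,y^l\langle c_l,Z_i\rangle\,dS.
\]
Since $\frac3R\int_{|y|=R}y^l\partial_kU\,dS=-2\pi\delta_{kl}$, we find
\begin{align*}
\frac{(F,Z_i)}{4\pi^2}&=\partial_k\phi_{ik}-\tfrac12\partial_i(\phi_{kk}-\phi_{44})+\sigma_a\varepsilon_{ikj}\partial_k\phi_{j4}\\
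&=\partial_t\phi_{0i}-\tfrac12\partial_i\phi_{00}+\partial_i\phi_{44}+\sigma_a(\operatorname{curl}A^{(a)})_i.
\end{align*}
The second line uses $\B_\eta\phi=0$.

This expression is a sum over $b\ne a$. Fix $b$, and write $v=|v_{ab}|$, $\Gamma=\Gamma_{ab}$ and $\sigma=\sigma_a\sigma_b$. After rotating $y$ and $y_b$ we have $y_b=(\Gamma(y^1-vt),y^2,y^3)$. Then the relevant components of $\phi_b$ are
\[
\phi_{00}=\Gamma^2v^2U_b,\qquad\phi_{01}=-\Gamma^2vU_b,\qquad\phi_{02}=\phi_{03}=0,\qquad\phi_{44}=-U_b.
\]
Put $D=(2\Gamma v^2)^{-1}$. At $(1,0)$ we have $\partial_1U_b=D$, $\partial_tU_b=-vD$ and $(\operatorname{curl}A_b)_1=\sigma_bD/\Gamma$. The transverse components of $\partial_yU_b$ and $\operatorname{curl}A_b$ vanish there. So the contribution of $b$ points along $v_{ab}$, with coefficient
\[
D\Big(\frac{\Gamma^2-1}2-1+\frac\sigma\Gamma\Big)=\frac{\Gamma^3-3\Gamma+2\sigma}{4(\Gamma^2-1)}=\frac{(\Gamma-\sigma)^2(\Gamma+2\sigma)}{4(\Gamma^2-1)}.
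\]
Summing over $b$ gives \eqref{eq:kappa}.

\end{document}
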